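\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, mathrsfs}

\newtheorem{introthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\dens}{\operatorname{dens}}
\newcommand{\eps}{\varepsilon}

\title{Nonseparable Nuclear C*-algebras Fail the Lifting Property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the converse of the Choi--Effros lifting theorem: a nuclear $C^*$-algebra with the lifting property (LP) is separable. We also show that every $C^*$-algebra with the LP has density character at most $\aleph_1$, which is optimal, and we characterize the LP in terms of separable subalgebras. For a discrete group $G$, we deduce that $C^*(G)$ fails the LP if $G$ has an uncountable subgroup which is amenable or satisfies a law, or if $|G|>\aleph_1$.
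\end{abstract}

\maketitle

\section{Introduction}

A $C^*$-algebra $A$ has the \textit{lifting property} (LP) if each completely positive contractive (cpc) map from $A$ to a quotient $B/J$ comes from a cpc map into $B$. Choi and Effros \cite{CE} established the LP for separable nuclear $C^*$-algebras, and Kirchberg \cite{KIR} did so for the full $C^*$-algebra of the countable free group $\mathbb{F}_\infty$. The local version of the property holds for all nuclear algebras. According to a recent preprint of Dong and Tao \cite{DT}, it is strictly weaker than the LP even for separable algebras.

Much less is known about the LP for nonseparable algebras. The classical algebra without it is $\ell^\infty/c_0$; see \cite[\S 3]{OZA}. Fournier-Facio and Willett \cite[1.13]{FW} raised the problem for uncountable groups, and Gould \cite{GOU} proved that $C^*(G)$ fails the LP when $G$ has an uncountable abelian subgroup. He uses forcing and masas of the Calkin algebra to show that $C(X)$ fails the LP if $X$ is totally disconnected, is not extremally disconnected, and has no $G_\delta$ points. The other close antecedent of our work is a theorem of Ditor and Haydon \cite{DH}: if the probability measures on a compact space $X$ form an absolute retract, then $X$ has weight at most $\aleph_1$.

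Each of the first three cases of the following theorem contains Gould's result on groups.

\begin{introthm}\label{grp}[Theorem \ref{grp2}]
Let $G$ be a discrete group. Then $C^*(G)$ fails the LP in each of the following cases:
\begin{enumerate}
\item $G$ has an uncountable amenable subgroup;
\item $G$ has an uncountable subgroup satisfying a nontrivial law;
\item $G$ has a countable subgroup $K$ such that $K\cap gKg^{-1}$ is infinite for uncountably many $g\in G$;
\item $|G|>\aleph_1$.
\end{enumerate}
In particular, for amenable $G$, the algebra $C^*(G)$ has the LP if and only if $G$ is countable.
\end{introthm}

Cases (1) and (4) have nothing to do with groups. The first comes from the fact that separability is necessary in every instance of the Choi--Effros theorem, even if one only asks for completely bounded lifts of $*$-homomorphisms.

\begin{introthm}\label{nuc}[Theorem \ref{nuc2}]
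For every nonseparable exact $C^*$-algebra $A$, there is a surjective $*$-homomorphism $B\to A$ with no completely bounded linear right inverse. In particular, a nuclear $C^*$-algebra has the LP if and only if it is separable, and $C(X)$ has the LP if and only if $X$ is metrizable.
\end{introthm}

Case (4) comes from a description of the LP for arbitrary $C^*$-algebras. We write $\dens(A)$ for the density character of $A$. We call an inclusion $A_0\subseteq A_1$ \textit{uniformly open} if restriction of unital completely positive (ucp) maps from $A_1$ to $A_0$ is open for the point-norm topologies, uniformly in the map and in its codomain (definition \ref{open}).

\begin{introthm}\label{char}[Theorem \ref{char2}]
For a unital $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ has the LP;
\item $\dens(A)\leq\aleph_1$, and every surjective unital $*$-homomorphism onto $A$ has a ucp right inverse;
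\item $A$ is the union of a continuous chain $(A_\alpha)_{\alpha<\omega_1}$ of separable unital $C^*$-subalgebras with the LP such that each inclusion $A_\alpha\subseteq A_{\alpha+1}$ is uniformly open.
\end{enumerate}
The bound $\aleph_1$ is attained.
\end{introthm}

Here a chain is \textit{continuous} if it is increasing and $A_\beta=\overline{\bigcup_{\alpha<\beta}A_\alpha}$ for limit ordinals $\beta$. Nonunital algebras are covered by passing to the unitization.

The proofs are in ZFC and do not use forcing. The main step is to show that an algebra with the LP contains a large family of elements on which ucp maps can be prescribed almost arbitrarily. Infinitely many such elements are incompatible with exactness, and $\aleph_2$ of them are incompatible with the multiplication.

The bound in theorem \ref{grp}(4) is also optimal (remark \ref{sharp}). For groups of cardinality exactly $\aleph_1$, theorem \ref{char} gives a necessary and sufficient condition, but it is an analytic one. We do not have a purely group-theoretic criterion, and we do not know whether such a group must contain $\mathbb{F}_2$ if its $C^*$-algebra has the LP.

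\subsection{Acknowledgements}

Several ideas are borrowed. Gould \cite{GOU} also lifts into a universal $C^*$-algebra generated by contractions, and we pass to subgroups as he does. The threshold $\aleph_1$ is suggested by \cite{DH}. Closing off under a retraction to obtain a chain of open maps is the method of Haydon \cite{HAY} and Shchepin \cite{SHC}. Lemma \ref{patch} combines Arveson's use of quasicentral approximate units \cite{ARV} with the successive approximation familiar from Michael's selection theorem. The combinatorial step in lemma \ref{size} is Kuratowski's free set theorem \cite{KUR}.

\section{Proof of Theorem \ref{char}}

In this section, $C^*$-algebras other than ideals are unital unless stated otherwise, as are subalgebras and $*$-homomorphisms. The quotient map $B\to B/J$ is denoted by $\pi$. For a finite set $F$, we put $\|\phi-\psi\|_F:=\max_{a\in F}\|\phi(a)-\psi(a)\|$.

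Say that $A$ has the \textit{unital lifting property} (ULP) if every ucp map $A\to B/J$ has a ucp lift. The LP implies the ULP, because a cpc lift $\theta$ of a ucp map can be replaced by $\theta+\nu(\cdot)(1-\theta(1))$ for any state $\nu$. The converse is standard for separable algebras, and will be obtained in general along the way.

For a set $T$, let $D_T$ be the universal $C^*$-algebra generated by self-adjoint contractions $z_t$, $t\in T$. An \textit{assignment} is a map $f$ from $T$ to the self-adjoint contractions of some $B$. It induces a $*$-homomorphism $\hat f:D_T\to B$ with $\hat f(z_t)=f(t)$. For $S\subseteq T$, we identify $D_S$ with the subalgebra of $D_T$ generated by the $z_t$, $t\in S$. Every element of $D_T$ lies in $D_S$ for some countable $S$.

An \textit{$\eps$-modulus} for $d\in D_T$ is a pair $(F,\delta)$, with $F\subseteq T$ finite and $\delta>0$, such that
\[\|f-g\|_F\leq\delta\quad\Longrightarrow\quad\|\hat f(d)-\hat g(d)\|\leq\eps\]
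for all $B$ and all assignments $f,g:T\to B$. Approximating $d$ by a polynomial in the generators shows that $\eps$-moduli exist for all $\eps>0$.

Given $A$, let $I=I(A)$ be its set of self-adjoint contractions. A ucp map $\phi:A\to B$ restricts to an assignment on $I$, so it induces $\hat\phi:D_I\to B$. We begin with a lifting problem whose solutions recover $\phi$ from $\hat\phi$.

\begin{lem}\label{univ}
There are an ideal $J_A$ of $D_I$ and a ucp map $\iota_A:A\to D_I/J_A$ such that every linear lift $\sigma:A\to D_I$ of $\iota_A$ satisfies
\begin{equation}\label{rec}
\hat\phi\sigma=\phi\qquad\text{for every }B\text{ and every ucp map }\phi:A\to B.
\end{equation}
\end{lem}

\begin{proof}
Let $J_A$ be the intersection of the ideals $\ker\hat\phi$. Choose one $\phi$ for each ideal which occurs, and let $\Phi$ be the direct sum of the chosen maps. Then $\hat\Phi$ identifies $D_I/J_A$ with its range. This range contains $\Phi(A)$, since $\Phi(a)=\hat\Phi(z_a)$ for $a\in I$. Thus $\Phi$ defines a ucp map $\iota_A$ with $\iota_A(a)=z_a+J_A$ for $a\in I$. If $\sigma$ lifts $\iota_A$ and $a\in I$, then $\sigma(a)-z_a\in J_A$, so $\hat\phi\sigma(a)=\phi(a)$. Finally, $I$ spans $A$.
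\end{proof}

The next lemma is the source of both restrictions on the size of an algebra with the LP.

\begin{lem}\label{indep}
Let $\sigma$ be a linear lift of $\iota_A$, let $\kappa\leq\dens(A)$ be an uncountable regular cardinal, and let $\eps>0$. There are $x_\alpha\in I$, $\alpha<\kappa$, with the following property. For every $B$ and all self-adjoint contractions $b_\alpha\in B$, there is a $*$-homomorphism $\rho:D_I\to B$ such that
\[\|\rho\sigma(x_\alpha)-b_\alpha\|\leq\eps\qquad(\alpha<\kappa).\]
\end{lem}

\begin{proof}
Suppose that $Y\subseteq I$ and $|Y|<\kappa$. The closed real span of $Y\cup\{1\}$ is a proper subspace of $A_{\mathrm{sa}}$, so it is annihilated by a hermitian functional $\mu$ of norm $2$. Since $\mu(1)=0$, the Jordan decomposition $\mu=\phi^+-\phi^-$ consists of two states, and they agree on $Y$. If $x\in I$ satisfies $\mu(x)>2-\eps/2$, then $|\phi^\pm(x)\mp1|\leq\eps/2$.

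We can therefore choose, by recursion on $\alpha<\kappa$, elements $x_\alpha\in I$, states $\phi_\alpha^\pm$, and $\eps/2$-moduli $(F_\alpha,1/n_\alpha)$ for $\sigma(x_\alpha)$, with $n_\alpha\in\mathbb{N}$, such that
\[|\phi_\alpha^\pm(x_\alpha)\mp1|\leq\eps/2,\qquad \phi_\alpha^+=\phi_\alpha^-\ \text{ on }\bigcup_{\beta<\alpha}F_\beta.\]
By the $\Delta$-system lemma, after passing to $\kappa$ many indices, we may assume that $n_\alpha=n$ is constant and that $F_\alpha\cap F_\beta=R$ for all $\alpha\neq\beta$. Discard the least remaining index. Then $\phi_\alpha^+=\phi_\alpha^-$ on $R$ for every remaining $\alpha$. As $[-1,1]^R$ is totally bounded, we may pass to $\kappa$ many indices once more and find $c:R\to[-1,1]$ with $\|\phi_\alpha^+-c\|_R\leq1/n$ for all $\alpha$. We claim that the resulting family, reindexed by $\kappa$, is as required.

Given the $b_\alpha$, define ucp maps $\phi_\alpha:A\to B$ by
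\[\phi_\alpha(a):=\phi_\alpha^+(a)\frac{1+b_\alpha}{2}+\phi_\alpha^-(a)\frac{1-b_\alpha}{2}.\]
Then $\|\phi_\alpha(x_\alpha)-b_\alpha\|\leq\eps/2$, and $\phi_\alpha(a)=\phi_\alpha^+(a)1$ for $a\in R$. The sets $F_\alpha\setminus R$ are pairwise disjoint, so there is an assignment $f:I\to B$ which equals $c(\cdot)1$ on $R$ and $\phi_\alpha$ on $F_\alpha\setminus R$ for every $\alpha$. We have $\|f-\phi_\alpha\|_{F_\alpha}\leq1/n$. By \eqref{rec},
\[\|\hat f\sigma(x_\alpha)-\phi_\alpha(x_\alpha)\|=\|\hat f\sigma(x_\alpha)-\hat\phi_\alpha\sigma(x_\alpha)\|\leq\eps/2.\]
Take $\rho:=\hat f$.
\end{proof}

To bound the density, we glue three states into a single state under which three of the $x_\alpha$ are pairwise almost opposite.

\begin{lem}\label{size}
If $A$ has the ULP, then $\dens(A)\leq\aleph_1$.
\end{lem}

\begin{proof}
Assume that $\dens(A)\geq\aleph_2$, and let $\sigma$ be a ucp lift of $\iota_A$. Let $\Omega:=\{-1,1\}^{\omega_2}$, with Haar measure $m$ and coordinate functions $r_\alpha$. Lemma \ref{indep} gives $x_\alpha\in I$, $\alpha<\omega_2$, and a ucp map $\Psi:A\to C(\Omega)$ with $\|\Psi(x_\alpha)-r_\alpha\|\leq1/128$. For a two-element set $p=\{\alpha,\beta\}$, put
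\[y_p:=\tfrac12(x_\alpha x_\beta+x_\beta x_\alpha),\qquad r_p:=r_\alpha r_\beta.\]
Fix $t\in\Omega$, and let $\xi$ be the GNS vector of the state $\Psi(\cdot)(t)$. Then
\[\|r_\alpha(t)x_\alpha\xi-\xi\|^2\leq2-2r_\alpha(t)\Psi(x_\alpha)(t)\leq1/64.\]
Hence $|r_p(t)\langle x_\alpha\xi,x_\beta\xi\rangle-1|\leq1/4$, and so $\|\Psi(y_p)-r_p\|\leq1/4$. Define
\[c(a):=\int\Psi(a)\,dm,\qquad c_p(a):=\int\Psi(a)r_p\,dm,\qquad\phi_p:=c-c_p.\]
Since $(1-r_p)\,dm$ is a probability measure supported where $r_p=-1$, the functional $\phi_p$ is a state with $\phi_p(y_p)\leq-3/4$.

Choose a $1/8$-modulus $(F_p,\delta_p)$ for $\sigma(y_p)$. The functions $r_p$ are orthonormal. By Bessel's inequality, only finitely many pairs $p'$ satisfy $|c_{p'}(a)|>\delta_p/2$ for some $a\in F_p$. Let $N(p)\subseteq\omega_2$ be the union of these pairs, which is a finite set. Choose successively
\begin{align*}
\gamma&\in\omega_2\setminus\Big(\omega_1\cup\bigcup_{p\subseteq\omega_1}N(p)\Big),\\
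\beta&\in\omega_1\setminus\Big(\omega\cup\bigcup_{n<\omega}N(\{n,\gamma\})\Big),\\
\alpha&\in\omega\setminus N(\{\beta,\gamma\}).
\end{align*}
Let $p_1,p_2,p_3$ be the three pairs in $\{\alpha,\beta,\gamma\}$. The point omitted by $p_i$ is not in $N(p_i)$, and it belongs to $p_j$ for $j\neq i$. Therefore
\[|c_{p_j}(a)|\leq\delta_{p_i}/2\qquad(a\in F_{p_i},\ j\neq i).\]

For $a\in I$, let $f(a)$ be the point of $[-1,1]$ nearest to $c(a)-\sum_{j=1}^3c_{p_j}(a)$. Since $\phi_{p_i}(a)\in[-1,1]$, the last estimate gives $\|f-\phi_{p_i}\|_{F_{p_i}}\leq\delta_{p_i}$. By \eqref{rec}, the state $\nu:=\hat f\sigma$ satisfies $\nu(y_{p_i})\leq\phi_{p_i}(y_{p_i})+1/8\leq-5/8$ for each $i$. This is absurd, because
\[0\leq\nu\big((x_\alpha+x_\beta+x_\gamma)^2\big)\leq3+2\sum_{i=1}^3\nu(y_{p_i})\leq3-\frac{15}{4}.\qedhere\]
\end{proof}

\begin{rem}
Only abelian codomains were used here. If the state space of $A$ is an absolute retract, then a retraction of $[-1,1]^I$ onto it gives a ucp map $\sigma:A\to C([-1,1]^I)$ satisfying \eqref{rec} for abelian $B$. The same proof then shows that $\dens(A)\leq\aleph_1$, which extends the Ditor--Haydon theorem to all unital $C^*$-algebras.
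\end{rem}

We turn to the structure of algebras of density at most $\aleph_1$.

\begin{defn}\label{open}
An inclusion $A_0\subseteq A_1$ is \textit{uniformly open} if, for every finite $F\subseteq A_1$ and $\eps>0$, there are a finite $F_0\subseteq A_0$ and $\delta>0$ with the following property. For every $B$ and all ucp maps $\phi:A_1\to B$ and $\psi_0:A_0\to B$ with $\|\phi-\psi_0\|_{F_0}\leq\delta$, there is a ucp extension $\psi:A_1\to B$ of $\psi_0$ with $\|\phi-\psi\|_F\leq\eps$.
\end{defn}

\begin{lem}\label{inv}
Let $\sigma$ be a ucp lift of $\iota_A$. Call a $C^*$-subalgebra $A_0\subseteq A$ \emph{invariant} if $\sigma(A_0)\subseteq D_{I\cap A_0}$.
\begin{enumerate}
\item The closure of the union of a chain of invariant subalgebras is invariant, and every separable subset of $A$ lies in a separable invariant subalgebra.
\item Invariant subalgebras have the ULP.
\item Every inclusion $A_0\subseteq A_1$ of invariant subalgebras is uniformly open.
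\end{enumerate}
\end{lem}

\begin{proof}
The first assertion of (1) follows from the continuity of $\sigma$. If $C\subseteq A$ is a separable subalgebra, then $\sigma(C)\subseteq D_S$ for some countable $S\subseteq I$. Replace $C$ by $C^*(C,S)$, repeat countably many times, and take the closure of the union. This proves the second assertion.

Let $A_0$ be invariant, let $\psi_0:A_0\to B$ be ucp, and let $f:I\to B$ be an assignment agreeing with $\psi_0$ on $I\cap A_0$. We claim that
\begin{equation}\label{rec2}
\hat f\sigma|_{A_0}=\psi_0.
\end{equation}
Indeed, represent $B$ faithfully on a Hilbert space $\mathcal H$, and use Arveson's theorem to extend $\psi_0$ to a ucp map $\psi:A\to\mathscr{B}(\mathcal H)$. Then $\hat f$ and $\hat\psi$ agree on $D_{I\cap A_0}$, so \eqref{rec2} follows from \eqref{rec}.

For (2), let $\phi:A_0\to B/J$ be ucp. Self-adjoint contractions lift to self-adjoint contractions, so there is an assignment $f:I\to B$ with $\pi f=\phi$ on $I\cap A_0$. By \eqref{rec2} applied to $\pi f$, the ucp map $\hat f\sigma|_{A_0}$ lifts $\phi$.

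For (3), let $(F',\delta)$ be a common $\eps$-modulus for the elements of $\sigma(F)$, and put $F_0:=F'\cap A_0$. Given $\phi$ and $\psi_0$ as in definition \ref{open}, let $f$ equal $\phi$ on $I\cap A_1$ and $0$ elsewhere. Let $g$ equal $\psi_0$ on $I\cap A_0$ and $f$ elsewhere. Then $\|f-g\|_{F'}\leq\delta$. By \eqref{rec2}, we have $\hat f\sigma|_{A_1}=\phi$, and $\psi:=\hat g\sigma|_{A_1}$ extends $\psi_0$. The choice of $(F',\delta)$ gives $\|\phi-\psi\|_F\leq\eps$.
\end{proof}

Conversely, uniform openness allows a lift to be extended without altering it.

\begin{lem}\label{patch}
Let $A_0\subseteq A_1$ be uniformly open, where $A_1$ is separable and has the ULP. If $\phi:A_1\to B/J$ is ucp, then every ucp lift $\psi_0$ of $\phi|_{A_0}$ extends to a ucp lift of $\phi$. Consequently, condition (3) of theorem \ref{char} implies the ULP.
\end{lem}

\begin{proof}
Fix a ucp lift $\theta$ of $\phi$. By uniform openness, there are $F_0$ and $\delta$ such that a ucp map $A_0\to B$ has a ucp extension to $A_1$ whenever it is $\delta$-close on $F_0$ to one which does. Moving in small steps along the segment from $\theta|_{A_0}$ to $\psi_0$, we see that $\psi_0$ has a ucp extension.

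Let $\psi$ be any such extension, let $F\subseteq A_1$ be finite, and let $\eps>0$. We claim that there is a ucp extension $\psi'$ of $\psi_0$ such that, for $a\in F$,
\begin{equation}\label{step}
\|\pi\psi'(a)-\phi(a)\|\leq\eps,\qquad\|\psi'(a)-\psi(a)\|\leq\|\pi\psi(a)-\phi(a)\|+2\eps.
\end{equation}
Take an approximate unit $(u_\lambda)$ of $J$ which is quasicentral in $B$ \cite{ARV}, and put
\[\theta_\lambda(a):=u_\lambda^{1/2}\psi(a)u_\lambda^{1/2}+(1-u_\lambda)^{1/2}\theta(a)(1-u_\lambda)^{1/2}.\]
Each $\theta_\lambda$ is a ucp lift of $\phi$, and
\[\lim_\lambda\|\theta_\lambda(a)-\psi(a)\|=\lim_\lambda\|(1-u_\lambda)(\theta(a)-\psi(a))\|=\|\phi(a)-\pi\psi(a)\|.\]
The right side vanishes for $a\in A_0$. For large $\lambda$, uniform openness therefore provides a ucp extension $\psi'$ of $\psi_0$ with $\|\psi'-\theta_\lambda\|_F\leq\eps$, and \eqref{step} follows.

Choose finite sets $F_1\subseteq F_2\subseteq\cdots$ with dense union in $A_1$, and apply the claim successively with $F=F_n$ and $\eps=2^{-n}$. We obtain ucp extensions $\psi_n$ of $\psi_0$ with
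\[\|\pi\psi_n-\phi\|_{F_n}\leq2^{-n},\qquad\|\psi_{n+1}-\psi_n\|_{F_n}\leq2^{1-n}.\]
They converge pointwise in norm to the desired lift.

Finally, suppose that $(A_\alpha)$ is a chain as in theorem \ref{char}(3), and that $\phi:A\to B/J$ is ucp. Lift $\phi$ on the first algebra of the chain. Extend the lift at successor stages by what we have just proved, and at limit stages by continuity.
\end{proof}

We also need a supply of uniformly open inclusions. Below, $*$ denotes the full unital free product.

\begin{lem}\label{free}
If $A_0$ is separable and $C$ has a character, then $A_0\subseteq A_1:=A_0*C$ is uniformly open.
\end{lem}

\begin{proof}
Suppose that definition \ref{open} fails for $F$ and $\eps$. Since $A_0$ is separable, there are ucp maps $\phi^n:A_1\to B_n$ and $\psi_0^n:A_0\to B_n$ such that $\|\phi^n(a)-\psi_0^n(a)\|\to0$ for all $a\in A_0$, while no ucp extension of $\psi_0^n$ is $\eps$-close to $\phi^n$ on $F$. Put $B:=\prod_nB_n$, $J:=\bigoplus_nB_n$, $\phi:=(\phi^n)$ and $\psi_0:=(\psi_0^n)$. Then $\pi\psi_0=\pi\phi|_{A_0}$. We will construct ucp extensions $\psi_\lambda:A_1\to B$ of $\psi_0$ such that $\pi\psi_\lambda\to\pi\phi$ pointwise in norm. Fixing a large $\lambda$ and then a large coordinate $n$ gives a contradiction.

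Let $(E_0,\rho_0,\xi_0)$ and $(E_1,\rho_1,\xi_1)$ be the KSGNS dilations of $\psi_0$ and $\phi$ \cite[Chapter 5]{LAN}. Thus $E_i$ is a Hilbert $B$-module, $\rho_i:A_i\to\mathcal{L}(E_i)$ is a $*$-homomorphism, $\rho_i(A_i)\xi_iB$ has dense span, and
\[\psi_0=\langle\xi_0,\rho_0(\cdot)\xi_0\rangle,\qquad\phi=\langle\xi_1,\rho_1(\cdot)\xi_1\rangle.\]
Extend $\rho_0$ to $A_1$ by letting $C$ act through a character. Put $E:=E_0\oplus E_1$ and $\rho:=\rho_0\oplus\rho_1$. We write $\Theta_{\eta,\zeta}$ for the operator $\eta\langle\zeta,\cdot\rangle$ and $P_i$ for the projection $\Theta_{\xi_i,\xi_i}$. A bar denotes reduction modulo $J$, so that $\bar E=E/EJ$. Reduction maps $\mathcal{K}(E)$ onto $\mathcal{K}(\bar E)$.

Since $\pi\psi_0=\pi\phi|_{A_0}$, the formula
\[w(\bar\rho_0(a)\bar\xi_0b):=\bar\rho_1(a)\bar\xi_1b\qquad(a\in A_0,\ b\in B/J)\]
defines an inner product preserving module map $w:\bar E_0\to\bar E_1$ which intertwines the actions of $A_0$. It need not be adjointable. However, $w\Theta_{\eta,\zeta}=\Theta_{w\eta,\zeta}$, so $wk\in\mathcal{K}(\bar E_0,\bar E_1)$ for all $k\in\mathcal{K}(\bar E_0)$. Let $(k_\lambda)$ be an approximate unit of $\mathcal{K}(\bar E_0)$ which is quasicentral in $\mathcal{L}(\bar E_0)$. Lift $wk_\lambda$ to a contraction $Y_\lambda\in\mathcal{K}(E_0,E_1)$, and set
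\[X_\lambda:=\Theta_{\xi_1,\xi_0}+(1-P_1)Y_\lambda(1-P_0).\]
This is a contraction with $X_\lambda\xi_0=\xi_1$ and $X_\lambda^*\xi_1=\xi_0$. Both $wk_\lambda\bar P_0$ and $\bar P_1wk_\lambda=w\bar P_0k_\lambda$ converge to $w\bar P_0=\Theta_{\bar\xi_1,\bar\xi_0}$. Hence $\|\bar X_\lambda-wk_\lambda\|\to0$, and quasicentrality gives
\[\|\bar\rho_1(a)\bar X_\lambda-\bar X_\lambda\bar\rho_0(a)\|\to0\qquad(a\in A_0).\]

The self-adjoint contraction $Z_\lambda:=X_\lambda+X_\lambda^*$ on $E$ exchanges $\xi_0$ and $\xi_1$. So the unitary $U_\lambda:=Z_\lambda+i(1-Z_\lambda^2)^{1/2}$ satisfies $U_\lambda\xi_1=\xi_0$, and $\bar U_\lambda$ asymptotically commutes with $\bar\rho(a)$ for each $a\in A_0$. Let $\rho^\lambda:A_1\to\mathcal{L}(E)$ be the $*$-homomorphism which equals $U_\lambda^*\rho(\cdot)U_\lambda$ on $A_0$ and $\rho$ on $C$. Then $\bar\rho^\lambda\to\bar\rho$ pointwise on $A_0\cup C$, and hence on $A_1$. The maps $\psi_\lambda:=\langle\xi_1,\rho^\lambda(\cdot)\xi_1\rangle$ are as required.
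\end{proof}

\begin{lem}\label{model}
If $|T|\leq\aleph_1$, then $D_T$ has the LP.
\end{lem}

\begin{proof}
If $T$ is countable, there is a surjection $C^*(\mathbb{F}_\infty)\to D_T$, and lifting the generators $z_t$ gives a $*$-homomorphism which is right inverse to it. So $D_T$ inherits the LP from $C^*(\mathbb{F}_\infty)$; see \cite{KIR} or \cite[13.1.3]{BO}. Since $D_{\alpha+1}=D_\alpha*C([-1,1])$, lemmas \ref{free} and \ref{patch}, applied to the chain $(D_\alpha)_{\alpha<\omega_1}$, show that $D_T$ has the ULP when $|T|=\aleph_1$.

It remains to lift a cpc map $\phi:D_T\to B/J$ in this case. We may assume that $B$ is unital, as a lift into the unitization of $B$ takes values in $B$. Let $T':=T\cup\{s\}$ for a new point $s$, and define $q:D_{T'}\to D_T\oplus\mathbb{C}$ by $q(z_t):=(z_t,0)$ for $t\in T$ and $q(z_s):=(1,0)$. The map $\phi^+(d,c):=\phi(d)+c(1-\phi(1))$ is ucp, so $\phi^+q$ has a ucp lift $\theta$. Since $q(z_sdz_s)=(d,0)$ for $d\in D_T$, the cpc map $d\mapsto\theta(z_sdz_s)$ lifts $\phi$.
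\end{proof}

\begin{thm}\label{char2}
For a unital $C^*$-algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ has the LP;
\item $\dens(A)\leq\aleph_1$, and every surjective unital $*$-homomorphism onto $A$ has a ucp right inverse;
\item $A$ is the union of a continuous chain $(A_\alpha)_{\alpha<\omega_1}$ of separable unital $C^*$-subalgebras with the LP such that each inclusion $A_\alpha\subseteq A_{\alpha+1}$ is uniformly open.
\end{enumerate}
The bound $\aleph_1$ is attained.
\end{thm}

\begin{proof}
We know that (1) implies the ULP, and the ULP implies (2) by lemma \ref{size}. Assume (2). Then there are a surjection $q:D_T\to A$ with $|T|\leq\aleph_1$ and a ucp right inverse $s$ of $q$. If $\phi:A\to B/J$ is cpc, then $\phi q$ has a cpc lift $\theta$ by lemma \ref{model}, and $\theta s$ lifts $\phi$. Thus (1), (2) and the ULP are equivalent for every unital $C^*$-algebra.

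By lemma \ref{patch}, (3) implies the ULP. Conversely, if $A$ has the ULP, fix a ucp lift of $\iota_A$ and a dense subset $\{a_\alpha:\alpha<\omega_1\}$ of $A$. By lemma \ref{inv}(1), there is a continuous chain of separable invariant subalgebras with $a_\alpha\in A_{\alpha+1}$. Its union is closed because $\omega_1$ has uncountable cofinality, so the union is $A$. The remaining parts of lemma \ref{inv} give (3).

Finally, $D_{\omega_1}$ has the LP, and its generators are at mutual distance $2$.
\end{proof}

A cpc map from a nonunital algebra $A$ into a unital algebra extends to a ucp map on the unitization $A^+$ \cite[2.2.1]{BO}. It follows that $A$ has the LP if and only if $A^+$ has the ULP, so theorem \ref{char2} also describes the LP for nonunital algebras.

\section{Proof of Theorem \ref{nuc}}

The operator space $\max(\ell_1^n)$ is $\mathbb{C}^n$ with the matrix norms
\[\|c\|_{\max}:=\sup\Big\{\Big\|\sum_{i=1}^nc_i\otimes u_i\Big\|:u_i\in\mathscr{B}(\ell^2),\ \|u_i\|\leq1\Big\}\qquad(c_1,\dots,c_n\in M_k).\]
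We use two facts from \cite{PIS}; see also \cite[Chapters 17 and 21]{PIS2}. A finite-dimensional subspace of an exact $C^*$-algebra is, for each $\eps>0$, at completely bounded Banach--Mazur distance less than $1+\eps$ from a subspace of a matrix algebra. On the other hand, for $n\geq3$, the distance from $\max(\ell_1^n)$ to any $n$-dimensional subspace of a matrix algebra is at least $n/(2\sqrt{n-1})$.

\begin{lem}\label{ex}
Let $A$ be unital and nonseparable. If $\iota_A$ has a completely bounded linear lift $\sigma$, then $A$ is not exact.
\end{lem}

\begin{proof}
Apply lemma \ref{indep} with $\kappa=\aleph_1$ and $\eps=1/2$, and consider $x_1,\dots,x_n$. Let $c_1,\dots,c_n\in M_k$. Since the $x_i$ are contractions, $\|\sum_ic_i\otimes x_i\|\leq\|c\|_{\max}$.

Given contractions $u_i\in\mathscr{B}(\ell^2)$, choose $\rho:D_I\to M_2(\mathscr{B}(\ell^2))$ as in lemma \ref{indep} for
\[b_i:=\begin{pmatrix}0&u_i\\u_i^*&0\end{pmatrix},\]
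taking the other $b_\alpha$ to be $0$. The upper right entry $\psi$ of $\rho\sigma$ satisfies $\|\psi\|_{\mathrm{cb}}\leq\|\sigma\|_{\mathrm{cb}}$ and $\|u_i-\psi(x_i)\|\leq1/2$. Hence
\begin{align*}
\Big\|\sum_ic_i\otimes u_i\Big\|&\leq\Big\|\sum_ic_i\otimes\psi(x_i)\Big\|+\Big\|\sum_ic_i\otimes(u_i-\psi(x_i))\Big\|\\
&\leq\|\sigma\|_{\mathrm{cb}}\Big\|\sum_ic_i\otimes x_i\Big\|+\frac12\|c\|_{\max}.
\end{align*}
Taking the supremum over the $u_i$ gives $\|c\|_{\max}\leq2\|\sigma\|_{\mathrm{cb}}\|\sum_ic_i\otimes x_i\|$. So the span of $x_1,\dots,x_n$ is at distance at most $2\|\sigma\|_{\mathrm{cb}}$ from $\max(\ell_1^n)$. If $A$ were exact, we would have $n/(2\sqrt{n-1})\leq2\|\sigma\|_{\mathrm{cb}}$ for all $n\geq3$.
\end{proof}

This lemma already shows that a unital exact algebra with the LP is separable. Lemma \ref{model} lets us replace $\iota_A$ by a $*$-homomorphism.

\begin{thm}\label{nuc2}
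For every nonseparable exact $C^*$-algebra $A$, there is a surjective $*$-homomorphism $B\to A$ with no completely bounded linear right inverse. In particular, a nuclear $C^*$-algebra has the LP if and only if it is separable, and $C(X)$ has the LP if and only if $X$ is metrizable.
\end{thm}

\begin{proof}
First let $A$ be unital, and define $q:D_I\to A$ by $q(z_a):=a$. Suppose that $q$ has a completely bounded linear right inverse $s$. Choose a nonseparable set $T_0\subseteq I$ of cardinality $\aleph_1$. Recursively choose $T_{n+1}\supseteq T_n$ of cardinality $\aleph_1$ with $sq(D_{T_n})\subseteq D_{T_{n+1}}$. Put $T:=\bigcup_nT_n$ and $A':=q(D_T)$. Then $A'$ is a nonseparable exact $C^*$-algebra and $s(A')\subseteq D_T$. By lemma \ref{model}, the ucp map $\iota_{A'}q|_{D_T}$ has a ucp lift $\theta$. Now $\theta s|_{A'}$ is a completely bounded lift of $\iota_{A'}$, contrary to lemma \ref{ex}.

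If $A$ is nonunital, let $q$ be the surjection just constructed for the exact algebra $A^+$. A completely bounded right inverse of $q^{-1}(A)\to A$ would extend, by $1\mapsto1$, to one of $q$. So there is none.

An algebra with the LP has a cpc right inverse for every surjection onto it, and nuclear algebras are exact. The remaining assertions now follow from the Choi--Effros theorem.
\end{proof}

\section{Proof of Theorem \ref{grp}}

For $H\leq G$, the algebra $C^*(H)$ sits in $C^*(G)$ as the range of a conditional expectation \cite[\S 2.5]{BO}. Composing with this expectation shows that the LP passes from $C^*(G)$ to $C^*(H)$. To obtain further information about $G$, we show that uniform openness forces the elements outside $H$ to be asymptotically free from $H$.

\begin{lem}\label{words}
Suppose that $C^*(G)$ has the LP. Then every countable subgroup $K\leq G$ lies in a countable subgroup $H$ with the following property. For all $n\geq1$ and $g_1,\dots,g_n\in G\setminus H$, there is a finite set $F\subseteq H$ such that
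\[g_nh_n\cdots g_1h_1\neq e\qquad\text{for all }h_1,\dots,h_n\in H\setminus F.\]
\end{lem}

\begin{proof}
Let $A:=C^*(G)$, and fix a ucp lift of $\iota_A$. By lemma \ref{inv}(1), there are countable subgroups $K=H_0\leq H_1\leq\cdots$ and separable invariant subalgebras $A_j$ with $C^*(H_j)\subseteq A_j\subseteq C^*(H_{j+1})$. Put $H:=\bigcup_jH_j$. Then $C^*(H)$ is invariant, and so is $A$, so $C^*(H)\subseteq A$ is uniformly open.

Choose $\eps>0$ with $n\sqrt{2\eps}<1$, and take $F_0$ and $\delta$ as in definition \ref{open} for $\{g_1,\dots,g_n\}$ and $\eps$. Approximating $F_0$ from the group algebra, we find a finite symmetric set $F\subseteq H$ containing $e$ such that ucp maps on $C^*(H)$ which agree on $F$ are $\delta$-close on $F_0$.

Let $\tau$ be the canonical trace. For $k\in G\setminus\{e\}$, let $\chi_k:A\to M_2$ be the compression of the left regular representation to the span of $\delta_e$ and $\delta_k$. Then $\chi_k(k)$ sends the first basis vector to the second, and $\chi_k(g)=\tau(g)1$ for $g\in G\setminus\{k,k^{-1}\}$. Given $h_1,\dots,h_n\in H\setminus F$, consider the ucp maps into $M_{2n+1}$
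\[\phi:=\tau\oplus\chi_{g_1}\oplus\dots\oplus\chi_{g_n},\qquad\psi_0:=(\chi_{h_1}\oplus\dots\oplus\chi_{h_n}\oplus\tau)|_{C^*(H)}.\]
Both equal $\tau(\cdot)1$ on $F$. Hence $\psi_0$ has a ucp extension $\psi$ with $\|\psi(g_i)-\phi(g_i)\|\leq\eps$ for all $i$. In the standard basis $v_0,\dots,v_{2n}$, we have
\[\psi(h_i)v_{2i-2}=v_{2i-1},\qquad\phi(g_i)v_{2i-1}=v_{2i}.\]
Let $\rho$ be a Stinespring dilation of $\psi$ on a Hilbert space containing $\mathbb{C}^{2n+1}$. As $\rho(h_i)$ and $\rho(g_i)$ are unitary,
\[\rho(h_i)v_{2i-2}=v_{2i-1},\qquad\|\rho(g_i)v_{2i-1}-v_{2i}\|^2=2-2\operatorname{Re}\langle\psi(g_i)v_{2i-1},v_{2i}\rangle\leq2\eps.\]
Therefore $\|\rho(g_nh_n\cdots g_1h_1)v_0-v_{2n}\|\leq n\sqrt{2\eps}<1$. Since $v_0\perp v_{2n}$, the product is not $e$.
\end{proof}

\begin{thm}\label{grp2}
Let $G$ be a discrete group. Then $C^*(G)$ fails the LP in each of the following cases:
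\begin{enumerate}
\item $G$ has an uncountable amenable subgroup;
\item $G$ has an uncountable subgroup satisfying a nontrivial law;
\item $G$ has a countable subgroup $K$ such that $K\cap gKg^{-1}$ is infinite for uncountably many $g\in G$;
\item $|G|>\aleph_1$.
\end{enumerate}
In particular, for amenable $G$, the algebra $C^*(G)$ has the LP if and only if $G$ is countable.
\end{thm}

\begin{proof}
For an infinite group $G$ we have $\dens(C^*(G))=|G|$, and $C^*(G)$ is nuclear if $G$ is amenable. Since the LP passes to subgroups, (1) and the last assertion follow from theorem \ref{nuc2}. Case (4) follows from theorem \ref{char2}. For the other two cases, assume that $C^*(G)$ has the LP.

In case (2), we may suppose that $G$ itself is uncountable and satisfies a nontrivial law. Every finitely generated free group embeds in $\mathbb{F}_2$, so we may take the law to be a nonempty cyclically reduced word $w$ in two variables, say of length $n$. Let $H$ be an infinite subgroup given by lemma \ref{words}, and fix $g\in G\setminus H$. Let $F\subseteq H$ be a finite set which works for all $n$-tuples from $\{g,g^{-1}\}$. Since $H$ is infinite, we can successively choose $k_1,\dots,k_4\in H$ so that $k_i^{\pm1}k_j^{\pm1}\notin F$ for all $i\neq j$ and all choices of signs. Because $w$ is cyclically reduced, $w(k_1gk_2,k_3gk_4)$ is conjugate to a product $g_nh_n\cdots g_1h_1$ in which each $g_l$ is $g^{\pm1}$ and each $h_l$ has the form $k_i^{\pm1}k_j^{\pm1}$ with $i\neq j$. This product is not $e$, which contradicts the law.

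In case (3), take $H\supseteq K$ from lemma \ref{words}, and choose $g\notin H$ with $K\cap gKg^{-1}$ infinite. Let $F$ be the finite set for $(g_1,g_2)=(g,g^{-1})$. For all but finitely many $h_2\in K\cap gKg^{-1}$, both $h_2$ and $h_1:=g^{-1}h_2^{-1}g$ lie in $H\setminus F$. But $g^{-1}h_2gh_1=e$, a contradiction.
\end{proof}

\begin{rem}\label{sharp}
The cardinal in (4) cannot be lowered. Let $G$ be a free product of nontrivial finite groups indexed by $\omega_1$, and let $G_\alpha$ be generated by the first $\alpha$ factors. Countable full free products of separable unital algebras with the LP have the LP \cite{BOC,KIR}, so each $C^*(G_\alpha)$ has it. The inclusions $C^*(G_\alpha)\subseteq C^*(G_{\alpha+1})$ are uniformly open by lemma \ref{free}. Hence $C^*(G)$ has the LP by theorem \ref{char2}.
\end{rem}

\end{document}
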